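\documentclass[english,11pt,letterpaper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=470pt,textheight=610pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\title{Where the Factor Two Ends:\\ Total Weighted Completion Time of Precedence-Constrained Jobs on a Fixed Number of Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-preemptive scheduling of precedence-constrained jobs on a fixed number~$m$ of identical machines, with the total weighted completion time as objective. The approximation threshold is~$2$ on one machine, and it remains~$2$ for unit jobs on any fixed number of machines. We show that this fails for general jobs. Under the Small-Set Expansion Hypothesis, the problem is NP-hard to approximate within~$2.001$ for every fixed $m\ge1500$, even with only two distinct processing times. We also give, for every fixed~$m$, a polynomial-time algorithm with performance guarantee $\max\{2,\,9/4-1/m\}+\eps$, which can handle release dates. It is optimal for up to four machines and improves the best published guarantee of $2+2\ln2+\eps$. Thus the threshold equals~$2$ on few machines and exceeds~$2$ on a larger, but still constant, number of them.
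\end{abstract}

\section{Introduction}

On a single machine, the total weighted completion time of precedence-constrained jobs can be approximated within a factor of~$2$. Many algorithms attain this factor~\cite{HSSW97,CM99}, among them the round-robin rule of J\"ager and Warode~\cite{JW}, and it is best possible under a variant of the Unique Games Conjecture~\cite{BK09}. For identical parallel machines the exact approximability is unknown. J\"ager and Warode close their paper with this question for preemptive schedules. For non-preemptive schedules it appears in the survey of Schuurman and Woeginger~\cite{SW99}. We study the non-preemptive problem when the number~$m$ of machines is a constant, denoted $\mathrm Pm\mid\mathrm{prec}\mid\sum w_jC_j$.

Hall, Schulz, Shmoys, and Wein~\cite{HSSW97} gave a $7$-approximation algorithm for any number of machines. The guarantee was lowered to~$4$ by Munier, Queyranne, and Schulz (see~\cite{QS06}) and to $2+2\ln2+\eps\approx3.386+\eps$ by Li~\cite{Li20}. We know of no better published guarantee for a fixed $m\ge2$, and of no published lower bound above~$2$, even when $m$ is part of the input. Two results suggest that~$2$ might be the right answer. Sitters and Yang~\cite{SY18} reach $2+\eps$ on one machine with release dates. Garg, Kulkarni, and Li~\cite{GKL19} reach $2+\eps$ on any fixed number of machines when all jobs have unit length.

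We show that the result of Garg, Kulkarni, and Li does not extend to general jobs. Under the Small-Set Expansion Hypothesis (SSEH), no polynomial-time algorithm achieves the factor~$2.001$ on $1500$ machines unless $\mathrm P=\mathrm{NP}$. The additional loss is caused by job sizes. Our instances contain a thin sequence of jobs that leaves gaps too small for long jobs. In a yes-instance these gaps are filled with short jobs. In a no-instance almost no short job is available until almost all long jobs are finished, and the resulting waste comes on top of the usual factor~$2$.

The same waste is the only loss beyond~$2$ in our algorithm. We guess a constant number of jobs, after which the remaining non-negligible jobs are either tied to a short time interval or form only short chains. Jobs of the second kind are distributed by a linear program and a random threshold~$\alpha$. An $\alpha$-fraction of their volume is processed in the capacity that the linear program reserved for it, and time is inserted for the rest. What remains is to run both kinds of jobs side by side in a short interval. On up to four machines this fits into the factor~$2$, and in general it costs an additional $1/4-1/m$. Table~\ref{tab} lists the old and new bounds.

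\begin{table}[ht]
\centering
\caption{Old and new bounds for $\mathrm Pm\mid\mathrm{prec}\mid\sum w_jC_j$, with terms $\pm\eps$ omitted. The lower bounds are conditional.}
\label{tab}
\begin{tabular}{lcccc}
\toprule
&\multicolumn{2}{c}{upper bound}&\multicolumn{2}{c}{lower bound}\\
&old&new&old&new\\\midrule
$2\le m\le4$&$3.386$~\cite{Li20}&$2$&$2$~\cite{BK09}&\\
$5\le m<1500$&$3.386$~\cite{Li20}&$9/4-1/m$&$2$~\cite{BK09}&\\
$m\ge1500$&$3.386$~\cite{Li20}&$9/4-1/m$&$2$~\cite{BK09}&$2.001$\\\bottomrule
\end{tabular}
\end{table}

\paragraph{Further related results.}
Our lower bound needs a three-layer version of the bipartite gap problem of Bansal and Khot~\cite{BK09}. Bazzi and Norouzi-Fard~\cite{BN15} proposed a multi-layer version as a hypothesis, and Manurangsi~\cite{Man18} obtained a two-layer statement from SSEH. We derive what we need from SSEH. The use of vertex tuples follows Raghavendra, Steurer, and Tulsiani~\cite{RST12}. The soundness proof is an elementary form of the principle of Friedgut and Bourgain~\cite{Fri99} that a coarse threshold has a local cause. A proof of the Unique Games Conjecture has recently been announced~\cite{OAIugc}, but that conjecture is not known to imply SSEH.

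Several ingredients of the algorithm are known. The reduction to a bounded time horizon follows Sitters and Yang~\cite{SY18}. Shortening chains by fixing a few jobs is due to Levey and Rothvoss~\cite{LR16}. It was applied to completion times in~\cite{GKL19} and made combinatorial in~\cite{Li21,DW22}. Rounding by $\alpha$-points goes back to~\cite{PSW98,HSSW97}, and our Lemma~\ref{lem:insertion} is a relative of Li's bound on the busy time under a uniformly random threshold~\cite{Li20}.

For the makespan objective, list scheduling has guarantee $2-1/m$~\cite{Gra66}, and the factor~$2$ is conditionally optimal when $m$ is part of the input~\cite{Sve11}. For unit jobs and fixed~$m$, exact polynomial-time algorithms have recently been given~\cite{OAI3,Jan26}. Kulkarni, Li, Tarnawski, and Ye~\cite{KLTY20} found evidence from integrality gaps that non-preemptive jobs of different sizes are harder. They also use a long chain to mark time.

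\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} fixes the notation. The lower bound is proved in Section~\ref{sec:hard}, using a gap problem whose hardness is shown in Section~\ref{sec:layers}. Section~\ref{sec:alg} contains the algorithm. The reduction to a bounded horizon is given in Appendix~\ref{apx}.

\section{Preliminaries and Notation}\label{sec:prelim}

An instance consists of a set~$J$ of jobs with positive integer processing times~$p_j$, weights~$w_j\ge0$, release dates~$r_j\ge0$, and a partial order~$\prec$. We may assume that $r_i\le r_j$ whenever $i\prec j$. A schedule gives every job a starting time $S_j\ge r_j$ and the completion time $C_j=S_j+p_j$. At most $m$ jobs may run at any time, and $i\prec j$ requires $C_i\le S_j$. The \emph{value} of the schedule is $\sum_jw_jC_j$. For $X\subseteq J$ we call $p(X)=\sum_{j\in X}p_j$ the \emph{volume} of~$X$ and define $w(X)$ analogously. The \emph{length} of a chain is its volume. The $O$-notation may hide factors that depend on~$m$.

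List scheduling starts an available job whenever a machine is free. We use Graham's observation~\cite{Gra66} for a job set~$X$ without release dates: there is a chain in~$X$ such that, whenever a machine is idle before $X$ is finished, a job of this chain is running. This remains true if machines are added over time.

In a regular edge-weighted graph, let $\mu(U)$ be the fraction of vertices in~$U$. Let $\Phi(U)$ be the probability that a random step from a random vertex of~$U$ leaves~$U$. SSEH was introduced in~\cite{RS10}. We use the following equivalent form from~\cite{RST12}; see also~\cite{Man18}.

\begin{hypothesis}[SSEH]
For all $\eta>0$ and $M\ge1$ there is $\sigma>0$ such that it is NP-hard to distinguish the following cases for a regular edge-weighted graph.
\begin{itemize}
\item Yes: some vertex set~$S$ has $\mu(S)=\sigma$ and $\Phi(S)\le\eta$.
\item No: every vertex set~$U$ with $\sigma/M\le\mu(U)\le M\sigma$ has $\Phi(U)\ge1-\eta$.
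\end{itemize}
\end{hypothesis}

For small~$\eta$ and large~$M$ we may assume that $M\sigma\le1/2$, because a random bisection has expansion at most about~$1/2$.

\section{Hardness Beyond Two}\label{sec:hard}

We reduce from the following problem.

\begin{lemma}\label{lem:layers}
Assume SSEH and let $\eps>0$. Given disjoint sets $L_0,L_1,L_2$ of the same size~$n$, with arcs from $L_0$ to~$L_1$ and from $L_1$ to~$L_2$, it is NP-hard to distinguish the following cases.
\begin{itemize}
\item Yes: there is a function~$u$ from $L_0\cup L_1\cup L_2$ to $[0,1]$ that is non-decreasing along arcs such that, in each layer and for each $t\in[0,1]$, the fraction of elements with $u\le t$ differs from~$t$ by at most~$\eps$.
\item No: for $i=1,2$, any set of at least $\eps n$ elements of~$L_i$ has at least $(1-\eps)n$ predecessors in~$L_{i-1}$.
\end{itemize}
\end{lemma}

Fix $m\ge1500$ and a large integer~$P$. Take an instance of this problem with $\eps=1/P^2$. By duplicating elements we may assume that $n\ge P^2$. Put
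\[
k=\Big\lceil\frac m5\Big\rceil,\qquad N=P^3n,\qquad T=12N,\qquad y=\frac km,\qquad\beta=\frac y{12},\qquad v=\frac{k+11}{12m}.
\]
The scheduling instance has no release dates and four kinds of jobs.
\begin{itemize}
\item Every element of~$L_0$ gives $36(m-k)N/(Pn)$ \emph{long jobs} of length~$P$.
\item Every element of~$L_1$ gives $33(k-1)N/n$ \emph{short jobs} of length~$1$.
\item Every element of~$L_2$ gives one \emph{sink} of length~$1$ and weight~$1/n$.
\item The \emph{clock} is a series of $N$ \emph{stages}. A stage consists of a \emph{burst} of $k$ mutually unrelated unit jobs, all of which precede a chain of $11$ unit jobs. Each stage precedes the next. The last job of the clock has weight~$\beta$.
\end{itemize}
All other weights are zero. For each arc, all jobs of its tail precede all jobs of its head. In the analysis we measure time in units of~$T$ and volume in units of~$mT$. Then the clock has volume~$v$, the long jobs have volume $r=3(1-y)$, and the short jobs have volume $f=3(y-v)$.

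\begin{example}
Suppose that long jobs block all but $h$ machines throughout a stage. Then the stage takes at least $11+k/h$ unit slots, and $h-1$ machines have no clock job during the $11$ slots of the chain. For $h=k$ the stage is fast but leaves large gaps. For $h=1$ it leaves no gaps but is slow. If short jobs are available to fill the gaps, the fast option costs nothing.
\end{example}

\begin{theorem}\label{thm:hard}
Assume SSEH. For every fixed $m\ge1500$ it is NP-hard to approximate $\mathrm Pm\mid\mathrm{prec}\mid\sum w_jC_j$ within~$2.001$, even if every processing time is $1$ or~$P$ for a constant~$P$.
\end{theorem}

We treat the two cases separately.

\begin{lemma}\label{lem:yes}
In the yes-case there is a schedule of value at most $\frac32-\frac23v+\beta+O(1/P)$.
\end{lemma}

\begin{proof}
Split $[0,1]$ into $3P$ equal intervals. Let \emph{slice}~$q$ consist of the jobs of those elements whose $u$-value lies in the $q$-th interval. It contains a fraction $1/(3P)\pm2\eps$ of each layer, and no job has a predecessor in a later slice. We use rounds $q=1,\dots,3P+1$. Round~$q$ processes the long jobs of slice~$q$ and the short jobs of slice~$q-1$, followed by the sinks of slice~$q-1$.

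Each of the first $P$ rounds also processes $N/P$ stages on $k$ machines, which takes time~$1/P$. On these machines the stages leave gaps of volume $(y-v)/P=f/(3P)$, which we fill with the short jobs. The other machines offer volume $(1-y)/P=r/(3P)$ for the long jobs. The jobs that do not fit and the sinks are appended in time $O(1/P^2)$. In each later round we use list scheduling, which takes time at most $(r+f)/(3P)+O(1/P^2)=(1-v)/P+O(1/P^2)$.

The clock is finished at time $1+O(1/P)$. Up to $O(1/P)$, one third of the sinks is completed evenly over $[0,1]$, and the rest evenly over $[1,3-2v]$. Their average completion time is at most $\frac13\cdot\frac12+\frac23(2-v)+O(1/P)$.
\end{proof}

\begin{lemma}\label{lem:no}
In the no-case every schedule has value at least $3-3v+3.83\beta-O(1/P)$.
\end{lemma}

\begin{proof}
We may assume that all jobs start at the beginning of a unit slot. We write $\gtrsim$ for inequalities that hold up to an additive $O(1/P)$, and we put $b=11/12$ and $U=r+f=3-3v$.

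Let $t_2$ be the first time at which $\eps n$ sinks are completed. The sinks contribute at least $(1-\eps)t_2$ to the value. By the no-property, a $(1-\eps)$-fraction of the short jobs is completed by~$t_2$. Let $t_1\le t_2$ be the first time at which $\eps n$ elements of~$L_1$ have a completed job. Then a $(1-\eps)$-fraction of the long jobs, but at most an $(\eps+m/n)$-fraction of the short jobs, is completed by~$t_1$. Let $z_1N$ and $z_2N$ be the numbers of stages completed by $t_1$ and by~$t_2$.

Consider a stage $i\le z_1N$, regarded as lasting from the end of stage $i-1$ to its own end. Let $h_i$ be the largest number of its burst jobs in one slot, and let $c_i$ be the number of long jobs started during the stage. The stage takes at least $11+k/h_i$ slots. In the slot with $h_i$ burst jobs at most $m-h_i$ long jobs are running. Hence, in each of the $11$ slots of the chain, at least $h_i-c_i$ machines do not run a long job. Together with the burst, this gives $k+11(h_i-c_i)$ machine slots that are not used by long jobs. The sum of the~$c_i$ is at most the number of long jobs, which is $O(N/P)$.

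Let $x$ be the average of $h_i/m$ over these stages, or $x=1$ if $z_1=0$. By convexity, they take time at least $z_1(b+\beta/x)$. Counting machine slots before~$t_1$ gives
\begin{equation}\label{eq:t1}
t_1\ge z_1(b+\beta/x)\qquad\text{and}\qquad t_1\gtrsim r+z_1(\beta+bx).
\end{equation}
Between $t_1$ and~$t_2$ the schedule processes almost all short jobs and at least $(z_2-z_1)N-1$ bursts. Therefore
\begin{equation}\label{eq:t2}
t_2\gtrsim U+z_2\beta+z_1bx.
\end{equation}
Let $C$ be the completion time of the clock. Every stage takes time at least~$1/N$. We distinguish three cases, using $U\ge2.94$ and $r\ge2.39$.

If $z_2<1$, then $C\gtrsim t_2+1-z_2\gtrsim U+1-z_2$. By~\eqref{eq:t2} the value is
\[
\gtrsim U+z_2\beta+\beta(U+1-z_2)\ge U+3.94\beta.
\]

If $z_1=1$, then $z_2=1$ and $C\ge b+\beta/x$. The value is
\[
\gtrsim U+\beta+bx+\beta b+\beta^2/x\ge U+\beta\bigl(1+b+2\sqrt b\bigr)\ge U+3.83\beta.
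\]

If $z_1<1=z_2$, then $C\gtrsim t_1+1-z_1$. By~\eqref{eq:t1} we have $t_1\gtrsim\frac45r+\frac15z_1(b+\beta/x)$. The value is
\[
\gtrsim U+\beta\Bigl(2+\frac45r\Bigr)+z_1\Bigl(bx+\frac{\beta^2}{5x}+\frac{\beta b}5-\beta\Bigr)\ge U+3.91\beta,
\]
because the last bracket is at least $\beta\bigl(2\sqrt{b/5}+b/5-1\bigr)\ge0$.
\end{proof}

We have $v=\beta+11/(12m)$ and $1/60\le\beta\le0.017$. Ignoring the terms $O(1/P)$, the bound of Lemma~\ref{lem:no} exceeds twice the bound of Lemma~\ref{lem:yes} by
\[
1.83\beta-\frac53v\ \ge\ \frac{0.163}{60}-\frac{1.528}{1500}\ >\ 0.00169.
\]
The bound of Lemma~\ref{lem:yes} is less than $1.51$. So the ratio exceeds $2.001$ if $P$ is a sufficiently large constant. This proves Theorem~\ref{thm:hard}.

Lemma~\ref{lem:layers} also recovers the known lower bound of $2-\eps$ for every fixed~$m$, now under SSEH. Replace each element of~$L_0$ by $P$ unit jobs of weight zero and each element of~$L_1$ by a sink. In units of $Pn/m$, processing slice after slice has value $1/2+O(1/P)$ in the yes-case. In the no-case every schedule has value at least $1-O(1/P)$.

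\section{Three Layers from Small-Set Expansion}\label{sec:layers}

This section proves Lemma~\ref{lem:layers}. It suffices to construct layers of polynomial size that carry probability distributions and satisfy the lemma with measures in place of fractions and with error~$2\eps$. We can then replace every element by at least one copy, so that each layer has $n$ elements and each distribution changes by at most~$\eps$ in total variation. Rescaling~$\eps$ gives the lemma.

Let $\eps<1/2$. Choose $\lambda\ge1$ such that every atom of a binomial distribution with variance at least $\lambda/2$ has probability at most~$\eps$. Put
\[
\xi=\frac\eps{64\lambda},\qquad I=\frac6\xi,\qquad c=\frac{\eps^2}{32\lambda},\qquad\tau=\frac{\eps^2}{16I},\qquad\gamma=\frac{\tau\eps^2}{16I}.
\]
Choose integers $h>6/\gamma$, $K>12/(\gamma\xi\lambda)$, and $d\ge4K/c$. Take a graph~$G$ from SSEH with
\[
M=10K\qquad\text{and}\qquad\eta=\min\Bigl\{\frac c{40K},\ \frac\eps{16\lambda d^{2h}}\Bigr\}.
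\]
Let $R=\lceil\lambda/\sigma\rceil$, $\Delta=\lceil\xi R\rceil$, and $R_i=R+2i\Delta$. Since $\sigma\le1/K$, we have $R\sigma\le2\lambda$, $\Delta\le2\xi R$, and $R_2\le(1+8\xi)R\le2R$.

A \emph{tree of depth~$j$} is a complete $d$-ary tree of depth~$j$ whose nodes are labeled with vertices of~$G$. In a random tree the root label is uniform, and each other label is an independent random neighbor of the label of the parent. The \emph{children} of a tree are its $d$ subtrees of depth $j-1$. Each child of a random tree is itself distributed as a random tree.

Layer~$L_i$ consists of all tuples of $R_i$ trees of depth~$ih$, with the product distribution. The predecessors of a tuple in~$L_i$ are obtained by choosing $R_{i-1}$ of its entries, in any order, and replacing each by one of its subtrees of depth $(i-1)h$. All parameters are constants, so the construction takes polynomial time.

\paragraph{The yes-case.}
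Call a tree \emph{marked} if one of its labels lies in~$S$. The number of marked entries of a tuple is non-decreasing along arcs. A marked tree has its root in~$S$, or one of its at most $2d^{2h}$ edges enters~$S$. So a random tree is marked with probability between $\sigma$ and $\sigma(1+2d^{2h}\eta)$.

Hence, in each layer the number of marked entries is binomial and can be coupled to dominate a variable with distribution $\mathrm{Bin}(R,\sigma)$. The two means differ by at most $2\lambda(8\xi+4d^{2h}\eta)\le\eps$, so the two variables differ with probability at most~$\eps$. Let $u$ be the distribution function of $\mathrm{Bin}(R,\sigma)$, evaluated at the number of marked entries. All atoms of $\mathrm{Bin}(R,\sigma)$ are at most~$\eps$, so $\lvert\Pr[u\le t]-t\rvert\le2\eps$ in every layer.

\paragraph{The no-case.}
We first show that small sets of trees grow when we pass to parents.

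\begin{lemma}\label{lem:expand}
In the no-case, let $B$ be a set of trees of depth~$j$ with measure at least~$c\sigma$. Then a random tree of depth $j+1$ has a child in~$B$ with probability at least~$K\sigma$.
\end{lemma}

\begin{proof}
Let $\varphi(a)$ be the probability that a random tree with root~$a$ lies in~$B$, scaled down so that $\E\varphi=c\sigma$. Let $\mathsf G$ be the operator that averages over a random neighbor, and let $\psi=\mathsf G\varphi$. The probability in question is at least $\E[1-(1-\psi)^d]\ge\frac12\E\min\{1,d\psi\}$. Put $Z=\{\psi>1/d\}$. If $\mu(Z)\ge2K\sigma$, we are done.

Otherwise let $Z'=\{\mathsf G1_Z>1/4\}$. Then $\mu(Z')\le4\mu(Z)$, so $Z\cup Z'$ is contained in a set~$U$ with $\sigma\le\mu(U)\le M\sigma$. Since $\mathsf G$ is symmetric and $\Phi(U)\ge1-\eta$,
\[
\E[\psi1_Z]=\E[\varphi\,\mathsf G1_Z]\le\frac{c\sigma}4+\E[1_U\,\mathsf G1_U]\le\frac{c\sigma}4+M\sigma\eta\le\frac{c\sigma}2.
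\]
So at least half of the mass of~$\psi$ lies outside~$Z$, and the probability is at least $dc\sigma/4\ge K\sigma$.
\end{proof}

Suppose that a subset of~$L_i$ has measure at least~$\eps$ while the set~$A$ of its predecessors has measure at most $1-\eps$. Consider a tuple of $r\ge R_{i-1}$ trees of depth $(i-1)h+j$. Call it \emph{good} if we always obtain an element of~$A$ by choosing $R_{i-1}$ entries, in any order, and replacing each by a subtree of depth $(i-1)h$. Goodness is preserved by permuting entries, by deleting entries down to length~$R_{i-1}$, and, for $j\ge1$, by replacing all entries with children. Hence the probability $\pi(j,r)$ that a random tuple is good is non-increasing in $j$ and in~$r$. By assumption it lies in $[\eps,1-\eps]$ for $0\le j\le h$ and $R_{i-1}\le r\le R_i$.

Let $s=\lceil1/(K\sigma)\rceil$, so that $s/\Delta\le2/(K\xi\lambda)\le1$. Choose $0\le j<h$ and $R_{i-1}\le r<R_{i-1}+\Delta$ uniformly at random. By telescoping, $\pi(j,r)-\pi(j,r+1)$ has expectation at most $1/\Delta$, and $\pi(j,r)-\pi(j+1,r+s)$ has expectation at most $1/h+s/\Delta<\gamma/3$. By Markov's inequality we can fix $j$ and~$r$ such that
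\begin{equation}\label{eq:flat}
(r+1)\bigl(\pi(j,r)-\pi(j,r+1)\bigr)\le I\qquad\text{and}\qquad\pi(j,r)-\pi(j+1,r+s)<\gamma.
\end{equation}
We show that the first inequality contradicts the second.

Let $X_1,\dots,X_{r+1}$ be independent random trees of depth $(i-1)h+j$. For a tuple~$x$ of at most $r$ such trees, let $a(x)$ be the probability that a random extension of~$x$ to length~$r$ is good. For a further tree~$\omega$, let $a(x)-g_x(\omega)$ be the probability that a random extension of $(x,\omega)$ to length $r+1$ is good. Then $0\le g_x\le1$. Put $B_x=\{\omega:g_x(\omega)\ge\tau\}$.

\begin{lemma}\label{lem:booster}
Let $t$ be uniform in $\{1,\dots,r+1\}$ and let $x=(X_1,\dots,X_{t-1})$. With probability at least $\eps^2/(8I)$, the set~$B_x$ has measure at least~$c\sigma$.
\end{lemma}

\begin{proof}
Write $X_{<t}=(X_1,\dots,X_{t-1})$. Let $F$ indicate that $(X_1,\dots,X_{r+1})$ is good, and let $F'$ indicate that $(X_1,\dots,X_r)$ is good. Consider
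\[
Z_t=\E[F\mid X_1,\dots,X_t]\qquad\text{and}\qquad H_t=(r+1)\,\E[F'-F\mid X_{<t}]=(r+1)\,\E_\omega\,g_{X_{<t}}(\omega).
\]
Then $(H_t)$ is a non-negative martingale, and its mean is at most~$I$ by~\eqref{eq:flat}. By the maximal inequality, with probability at least $1/2$ we have $H_t\le2I$ for all~$t$. In this event the sum $\sum_t(Z_t-Z_{t-1})\,1[H_t\le2I]$ equals $F-\pi(j,r+1)$, which has absolute value at least~$\eps$. The second moment of the sum is therefore at least $\eps^2/2$.

The terms of the sum are orthogonal. Since $Z_t=a(X_{<t})-g_{X_{<t}}(X_t)$, the conditional variance of~$Z_t$ given $X_{<t}=x$ is at most $\E_\omega\,g_x(\omega)^2$. For random~$t$ and $x=X_{<t}$, the variable
\[
Y=1[H_t\le2I]\,(r+1)\,\E_\omega\,g_x(\omega)^2
\]
thus satisfies $\E Y\ge\eps^2/2$. We always have $Y\le2I$. If $B_x$ has measure less than~$c\sigma$, then $Y\le2I\tau+(r+1)c\sigma\le\eps^2/4$, since $(r+1)\sigma\le4\lambda$. The claim follows.
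\end{proof}

Now take a random tuple of $r+s$ trees of depth $(i-1)h+j+1$, and let $X_1,\dots,X_r$ be the first children of its first $r$ entries. Choose $t$ and~$x$ as in Lemma~\ref{lem:booster}. Condition on $t$, on~$x$, and on the last $s$ entries. If the tuple is good, then so is $(X_1,\dots,X_r)$, which has conditional probability~$a(x)$. If one of the last $s$ entries has a child $\omega\in B_x$, then goodness even requires $(x,\omega,X_t,\dots,X_r)$ to be good, which has conditional probability at most $a(x)-\tau$.

Whenever $B_x$ has measure at least~$c\sigma$, such a child exists with probability at least $1-(1-K\sigma)^s\ge1/2$ by Lemma~\ref{lem:expand}. Since $\E\,a(x)=\pi(j,r)$, we obtain
\[
\pi(j+1,r+s)\le\pi(j,r)-\tau\cdot\frac{\eps^2}{8I}\cdot\frac12=\pi(j,r)-\gamma.
\]
This contradicts~\eqref{eq:flat} and completes the proof of Lemma~\ref{lem:layers}.

\section{Approximation on a Fixed Number of Machines}\label{sec:alg}

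Let $\rho=\max\{2,\,9/4-1/m\}$, and let $1/\eps\ge8$ be an integer. By Appendix~\ref{apx} it is enough to solve the following scaled task. We have $w(J)=1$, and there is an unknown \emph{reference schedule} of makespan at most~$1$, with times $S^*_j$ and~$C^*_j$. We have to find a schedule of value at most $\rho\sum_jw_jC^*_j+O(\eps)$. Note that $p(J)\le m$.

\paragraph{Windows.}
Let $\theta=\eps^{2/\eps+1}$, and let $\lfloor\cdot\rfloor_\theta$ and $\lceil\cdot\rceil_\theta$ denote rounding to multiples of~$\theta$. We guess a set~$\Pi$ of \emph{pivots}, together with both roundings of their reference starting and completion times. This gives every job a \emph{window} $[e_j,l_j]$. For a pivot it is $\bigl[\lfloor S^*_j\rfloor_\theta,\lceil C^*_j\rceil_\theta\bigr]$. For any other job let
\[
e_j=\max\bigl(\{\lfloor r_j\rfloor_\theta\}\cup\{\lfloor C^*_i\rfloor_\theta:i\in\Pi,\ i\prec j\}\bigr),\qquad
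l_j=\min\bigl(\{1\}\cup\{\lceil S^*_i\rceil_\theta:i\in\Pi,\ j\prec i\}\bigr).
\]
In the reference schedule every job runs inside its window. If $i\prec j$, then $e_i\le e_j$ and $l_i\le l_j$. Moreover, $e_j\ge\lfloor C^*_i\rfloor_\theta$ if $i$ is a pivot, and $l_i\le\lceil S^*_j\rceil_\theta$ if $j$ is a pivot.

\begin{lemma}\label{lem:pivots}
There is a set of at most $4m/\theta^3$ pivots such that every chain of non-pivots whose windows have length at least~$2\theta$ has length at most~$\theta$.
\end{lemma}

\begin{proof}
Start with $\Pi=\emptyset$ and consider the potential $\sum_{j\notin\Pi}p_j(l_j-e_j)\le m$. A violating chain has at most $2/\theta$ distinct windows. So it contains a subchain of length more than $\theta^2/2$ with a common window $[e,l]$. Choose a job~$j$ such that the part of the subchain up to~$j$ and the part from~$j$ on, both including~$j$, each contain at least half of this length. Add $j$ to~$\Pi$. If $S^*_j\le l-\theta$, the windows of the earlier jobs shrink by at least~$\theta$. Otherwise $C^*_j>e+\theta$, and the windows of the later jobs shrink by at least~$\theta$. In both cases the potential drops by at least $\theta^3/4$.
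\end{proof}

\paragraph{Blocks.}
Choose $\delta\in\{\eps^2,\eps^4,\dots,\eps^{2/\eps}\}$ such that the jobs with window length in $(\eps\delta,\delta/\eps]$ have volume at most~$m\eps$. This is possible because these $1/\eps$ ranges are disjoint. Put $K=1/\delta$. \emph{Block}~$k$ is the interval $[(k-1)\delta,k\delta]$, and \emph{boundary}~$k$ lies between blocks $k$ and $k+1$. We distinguish three types of jobs.
\begin{itemize}
\item A job is \emph{local} if its window lies in a block. Let $V_k$ be the volume of the local jobs of block~$k$. Chains among them have length at most~$\delta$.
\item A job is \emph{long} if it is a pivot with a window longer than $\delta/\eps$. Then $p_j\ge\delta/(2\eps)$, so there are at most $2m\eps K$ long jobs. A long job \emph{covers} the blocks contained in $[S^*_j,C^*_j]$.
\item All other jobs are \emph{flexible}. A flexible job is \emph{wide} if its window is longer than $\delta/\eps$, and \emph{irregular} otherwise.
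\end{itemize}
Chains of wide jobs have length at most~$\theta$ by Lemma~\ref{lem:pivots}. An irregular job with window length at most~$\eps\delta$ runs within distance~$\eps\delta$ of a boundary in the reference schedule. Hence the irregular jobs have volume at most~$3m\eps$.

Let $m_k$ be $m$ minus the number of long jobs covering block~$k$. At boundary~$k$ we reserve machines only for the long jobs that cover both adjacent blocks, so at least $\max\{m_k,m_{k+1}\}$ machines are free. A boundary is \emph{open} if it has a free machine. For a flexible job~$j$, let $a_j\le b_j$ be the first and the last boundary in the interior of its window.

\paragraph{The linear program.}
For flexible~$j$ and $a_j\le k\le b_j+1$, the variable $x_{jk}\ge0$ is the fraction of~$j$ processed in block~$k$. All other $x_{jk}$ are zero. With $s_k=\sum_jp_jx_{jk}$, we minimize $\sum_jw_j\sum_kk\delta\,x_{jk}$ subject to
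\[
\sum_kx_{jk}=1,\qquad\sum_{k'\le k}x_{ik'}\ge\sum_{k'\le k}x_{jk'}\quad(i\prec j\text{ flexible}),\qquad V_k+s_k\le m_k\delta.
\]
Let $x$ be an optimal solution. For $\alpha\in(0,1]$ and flexible~$j$, let $\kappa_j=\kappa_j(\alpha)$ be the smallest~$k$ with $\sum_{k'\le k}x_{jk'}\ge\alpha$. For a local job let $\kappa_j$ be its block, and for a long job the last block it covers. The reference schedule yields a feasible solution of the linear program. So for uniformly random~$\alpha$,
\begin{equation}\label{eq:lp}
\sum_{j\in J}w_j\,\delta\,\E[\kappa_j]\le\sum_{j\in J}w_jC^*_j+\delta.
\end{equation}

For a flexible job put $g_j=\min\{\kappa_j,b_j\}$. Boundary~$g_j$ is adjacent to block~$\kappa_j$, so it has at least $m_{\kappa_j}\ge1$ free machines. Let the \emph{deadline}~$d_j$ be the last open boundary that is at most $\min\{b_j,\kappa_j+1/\eps\}$. Then $a_j\le g_j\le d_j\le b_j$. Both $a_j$ and~$d_j$ are non-decreasing along~$\prec$.

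The schedule is a sequence of \emph{steps}: block~$1$, boundary~$1$, block~$2$, and so on. The \emph{budget} of block~$k$ is~$s_k$. The budget of boundary~$k$ is $(1-\alpha)\sum_{j:g_j=k}p_j$. A flexible job~$j$ is \emph{eligible} from boundary~$a_j$ on. Algorithm~\ref{alg} constructs the schedule.

\begin{algorithm}[ht]
\caption{Rounding for a given guess and a given~$\alpha$}\label{alg}
\begin{algorithmic}
\State Sort the flexible jobs by deadline, breaking ties by a linear extension of~$\prec$.
\State Leave all machines idle for time~$\delta$.
\ForAll{steps, in order}
\While{the volume assigned to the step is below its budget and an unassigned job is eligible}
\State assign the first unassigned eligible job to the step.
\EndWhile
\If{the step is boundary~$k$}
\State assign all unassigned jobs with deadline~$k$ to it; \Comment{overflow}
\State process the assigned jobs by list scheduling on the free machines.
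\Else
\State start the long jobs for which this block~$k$ is the first one covered;
\State process the local and the assigned jobs on $m_k$ machines by Lemma~\ref{lem:block};
\State wait until the step has lasted at least $(1+8\eps)\delta$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{example}
Suppose that many tiny jobs of volume~$m$ precede a single weighted job, and that $x$ spreads each job evenly over all blocks. We ignore terms of order~$\eps$. The first $\alpha K$ blocks process an $\alpha$-fraction of the jobs in time~$\alpha$. The next boundary processes the rest in time $1-\alpha$. The weighted job is completed at time~$1$, twice its value in the linear program.
\end{example}

\begin{theorem}\label{thm:alg}
For every fixed~$m$ and $\eps>0$ there is a deterministic polynomial-time algorithm for $\mathrm Pm\mid r_j,\mathrm{prec}\mid\sum w_jC_j$ with performance guarantee $\max\{2,\,9/4-1/m\}+\eps$.
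\end{theorem}

We try all polynomially many guesses, discard those for which the construction fails or gives an infeasible schedule, and return the best result. From now on consider the correct guess.

We first check feasibility. Jobs are assigned only to steps with a free machine. A long job covers at least $p_j/\delta-2\ge(1-4\eps)p_j/\delta$ blocks, so it is finished by the end of the last of them. Block~$k$ starts at time~$k\delta$ or later, which ensures that all release dates are met.

A flexible job is assigned between boundaries $a_j$ and~$b_j$. Its flexible predecessors are eligible no later and come earlier in the order, so they are assigned no later. A local predecessor in block~$k$ forces $a_j\ge k$, and a local successor in block~$k$ forces $b_j\le k-1$. In particular, the jobs assigned to a block are unrelated to its local jobs. The blocks of local jobs are non-decreasing along~$\prec$. Finally, the windows of the predecessors of a long job end by the start of the first block it covers, and the windows of its successors begin no earlier than the end of the last one. So all precedence constraints hold.

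The next three lemmas bound the durations of the steps.

\begin{lemma}\label{lem:overflow}
The total volume of the overflow is $O(\eps)$.
\end{lemma}

\begin{proof}
Let $b$ be the last boundary with overflow. Call a step \emph{saturated} if its while-loop reaches the budget and assigns only jobs with deadline at most~$b$. Boundary~$b$ is saturated. Consider the maximal run of saturated steps ending there, and let $a$ be its first boundary. If there is a step before the run, then after this step no eligible job with deadline at most~$b$ is left. So every job assigned in the run satisfies $a\le a_j\le g_j\le d_j\le b$.

For such a job, the amount $(1-\alpha)p_j$ is part of the budget of a boundary in the run. The amount $\alpha p_j$ is processed by~$x$ in the blocks $a,\dots,b+1$. The blocks $a+1,\dots,b$ belong to the run. So the assigned volume exceeds the total budget of the run by at most $s_a+s_{b+1}\le2m\delta$. All budgets in the run are reached, so this also bounds its overflow. Repeating the argument with the last earlier boundary with overflow gives disjoint runs that contain all overflow.

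The runs without wide jobs contribute at most~$3m\eps$. A run with a wide job~$j$ contains the boundaries $a_j,\dots,d_j$, and $\min\{b_j,\kappa_j+1/\eps\}-a_j\ge1/\eps-2\ge1/(2\eps)$. So the run contains at least $1/(2\eps)$ boundaries, or it contains an open boundary that is followed by one that is not open. There are at most $2\eps K$ runs of the first kind. There are at most $2m\eps K$ runs of the second kind, because each of them is adjacent to the start of a different long job. Their total overflow is $O(\eps K\delta)=O(\eps)$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $1\le m'\le m$, and let $X$ and~$Y$ be job sets with no precedence constraint between them. Suppose that chains have length at most~$\delta$ in~$X$ and at most~$c$ in~$Y$, and that $p(X)+p(Y)\le m'\delta+c'$. Then $X\cup Y$ can be scheduled efficiently on $m'$ machines with makespan at most $(\rho-1)\delta+p(X)/m'+c+c'$.
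\end{lemma}

\begin{proof}
Scale so that $\delta=1$. Put $V=p(X)$, $y=V+(\rho-2)m'$, and $h=\min\{m',\lfloor y\rfloor+1\}$. We have to achieve the makespan $1+y/m'+c+c'$. Process $X$ by list scheduling on $h$ machines. Process $Y$ by list scheduling on the other machines, and on all machines once $X$ is finished.

Until $X$ is finished, its machines have total idle time at most $h-1$. So $X$ is finished by time $1+(V-1)/h$. If $h=m'$, this is at most $1+y/m'$. Otherwise $h>y$. Since $\rho-2\ge1/4-1/m'$, we then have
\[
m'(V-1)=m'y-(\rho-2)m'^2-m'\le m'y-\frac{m'^2}4\le y^2\le hy,
\]
and again $X$ is finished by time $1+y/m'$.

If $Y$ is finished later than~$X$, the total idle time until then is at most $h-1+m'c$. Hence the makespan is at most $1+(h-1)/m'+c+c'$, and $h-1\le y$.
\end{proof}

From here on, quotients with $m_k=0$ have numerator zero and are read as zero.

\begin{lemma}\label{lem:insertion}
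Let $G\colon(0,1]\to\{1,\dots,K\}$ be non-decreasing, and let $\alpha$ be uniform. Then
\[
\E\Biggl[\ \sum_{i\text{ flexible},\ \kappa_i(\alpha)\le G(\alpha)}\frac{(1-\alpha)p_i}{m_{\kappa_i(\alpha)}}\Biggr]\le\E\Biggl[\sum_{k\le G(\alpha)}\frac{s_k}{m_k}\Biggr].
\]
\end{lemma}

\begin{proof}
Fix a flexible job~$i$ and write $1-\alpha=\int_\alpha^1\mathrm d\alpha'$. After exchanging the integrals, the contribution of~$i$ to the left-hand side is
\[
\int_0^1\!\int_0^{\alpha'}1[\kappa_i(\alpha)\le G(\alpha)]\,\frac{p_i}{m_{\kappa_i(\alpha)}}\,\mathrm d\alpha\,\mathrm d\alpha'\le\int_0^1\sum_{k\le G(\alpha')}\frac{p_ix_{ik}}{m_k}\,\mathrm d\alpha'.
\]
Here we used that $G(\alpha)\le G(\alpha')$ for $\alpha\le\alpha'$, and that $\kappa_i(\alpha)=k$ with probability~$x_{ik}$. Summing over~$i$ proves the lemma.
\end{proof}

In each step, the while-loop exceeds the budget by at most one job. The size of this job and the length of any chain of assigned jobs are both at most $\theta$ plus the volume of the irregular jobs assigned to the step. Summed over all steps, these quantities are $O(K\theta+\eps)=O(\eps)$. The overflow and the waiting also take total time $O(\eps)$. Apart from these terms, block~$k$ takes time at most $(\rho-1)\delta+V_k/m_k$ by Lemma~\ref{lem:block}, and boundary~$k$ takes time at most $\sum_{i:g_i=k}(1-\alpha)p_i/m_{\kappa_i}$.

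Fix a job~$j$ and put $G(\alpha)=\min\{K,\kappa_j(\alpha)+1/\eps+1\}$. Job~$j$ is completed by the end of boundary $\kappa_j+1/\eps$, and $\kappa_i\le g_i+1$ for every flexible job~$i$. Hence
\begin{equation}\label{eq:final}
C_j\le\sum_{k\le G(\alpha)}\Bigl((\rho-1)\delta+\frac{V_k}{m_k}\Bigr)+\sum_{i\text{ flexible},\ \kappa_i\le G(\alpha)}\frac{(1-\alpha)p_i}{m_{\kappa_i}}+O(\eps).
\end{equation}
By Lemma~\ref{lem:insertion} and the constraint $V_k+s_k\le m_k\delta$, the expectation of the right-hand side is at most
\[
\rho\,\delta\,\E[G(\alpha)]+O(\eps)\le\rho\,\delta\,\E[\kappa_j]+O(\eps).
\]
With~\eqref{eq:lp}, the expected value of the schedule is at most $\rho\sum_jw_jC^*_j+O(\eps)$.

Finally, all $\kappa_j$ are constant on each interval $(\alpha',\alpha'']$ between consecutive partial sums of~$x$. On such an interval the bound~\eqref{eq:final} is smallest at~$\alpha''$. So it suffices to try the polynomially many positive partial sums as values of~$\alpha$. This proves Theorem~\ref{thm:alg}.

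\section{Conclusion}

Assuming SSEH and $\mathrm P\ne\mathrm{NP}$, the approximation threshold of $\mathrm Pm\mid\mathrm{prec}\mid\sum w_jC_j$ is exactly~$2$ for $m\le4$, and it lies between $2.001$ and $9/4-1/m$ for every fixed $m\ge1500$. For unit jobs it is~$2$ for all fixed~$m$~\cite{GKL19}. So on constantly many machines, a second job size makes the problem strictly harder to approximate.

We have not determined the threshold for any $m\ge5$, nor the smallest~$m$ for which it exceeds~$2$. The constants in the lower bound were chosen to keep the proof short. The exponent in the running time of the algorithm grows with $m$ and $1/\eps$, so our upper bound does not apply when $m$ is part of the input.

\appendix
\section{Reduction to a Bounded Horizon}\label{apx}

The following decomposition adapts that of Sitters and Yang~\cite{SY18} to parallel machines. It uses the polynomial-time $4$-approximation algorithm for $\mathrm P\mid r_j,\mathrm{prec}\mid\sum w_jC_j$ from~\cite{QS06}.

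\begin{lemma}
Suppose that for every $\eps'>0$ there is a polynomial-time algorithm with the following property. Given an instance and a number~$H$ such that some schedule of value~$Q$ has makespan at most~$H$, it returns a schedule of value at most $\rho Q+\eps'Hw(J)$. Then there is a $(\rho+\eps)$-approximation algorithm for every $\eps>0$.
\end{lemma}

\begin{proof}
Compute a $4$-approximate schedule with completion times~$\tilde C_j$. Let $A$ be a large integer, choose $u\in\{0,\dots,A^2-1\}$ uniformly, and put $t_i=2^{u+iA^2}$ for $i\in\mathbb Z$. The groups $J_i=\{j:t_{i-1}<\tilde C_j\le t_i\}$ are ordered consistently with~$\prec$. Regard each of them as an instance with the induced order. Then $\sum_i\opt(J_i)\le\opt$.

Any schedule of~$J_i$ can be \emph{truncated} to makespan $H_i=(A+1)t_i$. Keep the jobs completed by time~$At_i$, and process the others as in the $4$-approximate schedule, shifted by~$At_i$. No completion time grows by more than a factor of $1+1/A$. So the assumed algorithm, applied to $J_i$ and~$H_i$ with $\eps'=2^{-A^2}/(A(A+1))$, returns a schedule of value at most
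\[
\rho\Bigl(1+\frac1A\Bigr)\opt(J_i)+\frac1A\sum_{j\in J_i}w_j\tilde C_j.
\]
Truncate this schedule and shift it by $\sum_{i'<i}H_{i'}\le2(A+1)t_{i-1}$. The shifted schedules together form a feasible schedule for~$J$.

For a fixed job~$j$, as $u$ varies, the largest threshold below~$\tilde C_j$ runs through $A^2$ distinct powers of two. Its expectation is therefore at most $2\tilde C_j/A^2$, and the expected shift of~$j$ is $O(\tilde C_j/A)$. Since $\sum_jw_j\tilde C_j\le4\,\opt$, the expected total value is at most $(\rho+O(1/A))\,\opt$. We try all values of~$u$ and return the best schedule.
\end{proof}

\end{document}
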